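# The Koch–Tataru theorem in domains with boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Navier–Stokes equations with the no-slip condition are globally well posed for small initial data in $BMO^{-1}$. The result holds in the half-space and in smooth bounded domains of every dimension. In dimensions two and three it holds in every bounded Lipschitz domain and above every Lipschitz graph, and in dimension three also in exterior Lipschitz domains. Scale-critical nonhomogeneous boundary data are allowed, with no smoothness assumed on the tangential part. The main tool is a weighted $L^1$ bound for the gradient of the Stokes Green tensor, obtained by an energy method.

## 1. Introduction

We study
$$
\partial_tu-\Delta u+\nabla p=-\operatorname{div}(u\otimes u),\quad \operatorname{div}u=0\ \text{ in }\Omega\times(0,\infty),\qquad u|_{t=0}=a,\quad u|_{\partial\Omega}=g. \tag{NS}
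$$

### 1.1. Previous results

For $\Omega=\mathbb R^n$, Koch and Tataru [KT] proved global well-posedness for small $a\in BMO^{-1}$. This is the accepted endpoint of the critical theory. The problem is ill posed in $\dot B^{-1}_{\infty,\infty}$ [BP], and on the torus uniqueness fails for large $BMO^{-1}$ data [CP]. Auscher and Frey [AuF] gave another proof, motivated in part by possible extensions to rough domains. A model with Neumann conditions is treated in [YZ].

With Dirichlet conditions, the known results concern smaller spaces.

* In the half-space and in smooth domains, they cover $L^n$, Morrey spaces, and Besov spaces of type $B^{-1+n/p}_{p,q}$ with $p<\infty$ [CPS, Am, AF, RZZ, CJ2, CJ3].
* Chang and Jin [CJ1] treated $g\ne0$ in the half-space, with $a\in\dot B^{s-2/q}_{q,q}$ and $g$ in anisotropic Besov spaces, where $0<s<2$ and $q=(n+2)/(s+1)$.
* In bounded Lipschitz domains of $\mathbb R^3$, the Fujita–Kato theory is due to Mitrea and Monniaux [MM]. The $L^3$ theory is due to Tolksdorf [To], building on Shen [Sh1].

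On the linear side, $L^\infty$ resolvent estimates for solenoidal forces are known in smooth domains [AG, AGH], in $C^1$ and planar Lipschitz domains [GS], and, very recently, in three-dimensional Lipschitz domains [Sh2]. See [BrG, BiG] for related endpoint results. In the half-space, explicit formulas give $L^\infty$ and pointwise estimates [So, KLLT]. A maximum modulus theorem for the nonstationary Stokes system is known in bounded $C^2$ domains [CC].

To my knowledge, the Koch–Tataru theorem with the no-slip condition was not known in any domain with boundary, including the half-plane.

### 1.2. Setting

A domain $\Omega\subset\mathbb R^n$ (open and connected) is **admissible** in each of the following cases:

1. $n\ge2$, and $\Omega$ is a half-space or a bounded $C^\infty$ domain;
2. $n\in\{2,3\}$, and $\Omega$ is a bounded Lipschitz domain or the region above a Lipschitz graph;
3. $n=3$, and $\Omega$ is an exterior Lipschitz domain.

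The Lipschitz constant $L$ is arbitrary. For graph domains, including the half-space, put $r_0=\infty$. Otherwise fix $r_0>0$ so small that $\Omega$ agrees with a rotated graph domain in each ball $B(z,C_Lr_0)$, $z\in\partial\Omega$, where $C_L$ is a large constant. Let $\nu$ be the outer normal, and put
$$d(x)=\operatorname{dist}(x,\partial\Omega),\qquad \kappa(x,r)=\min\Big(1,\frac{d(x)}{\min(r,r_0)}\Big)^{\alpha}.$$
The exponent $\alpha\in(0,\frac12)$ is fixed in Lemma 4. Functions on $\Omega$ are extended by zero. Implicit constants depend on $\Omega$ but are unchanged by dilations.

Let $H$ and $V$ be the closures of the solenoidal $C_c^\infty(\Omega)$ fields in $L^2$ and $H^1$. Let $\mathbb P$ be the orthogonal projection onto $H$, let $A$ be the Stokes operator on $H$, and put $S(t)=e^{-tA}$. For $F\in L^2$, define $K(t)F=S(t)\mathbb P\operatorname{div}F\in H$ by
$$(K(t)F,v)=-\int F:\nabla S(t)v,\qquad v\in H.$$
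The Green tensor $G=(G_i)$ is defined by $G_i(t,x,\cdot)\in H$ and $(S(t)v)_i(x)=(v,G_i(t,x,\cdot))$. Spatial operators applied to $G$ act on its last variable.

The Koch–Tataru norms are
$$\|u\|_X=\operatorname*{ess\,sup}_{t>0}\sqrt t\,\|u(t)\|_\infty+\sup_{x,r}\Big(r^{-n}\int_0^{r^2}\!\!\int_{B(x,r)}|u|^2\Big)^{1/2},$$
$$\|F\|_Y=\operatorname*{ess\,sup}_{t>0}t\,\|F(t)\|_\infty+\sup_{x,r}\,r^{-n}\int_0^{r^2}\!\!\int_{B(x,r)}|F| .$$

Let $BMO^{-1}(\Omega)$ be the space of restrictions to $\Omega$ of distributions $\operatorname{div}\Psi$ with $\Psi\in BMO(\mathbb R^n)^{n\times n}$, normed by $\inf\|\Psi\|_{BMO}$. It contains the restriction of $\dot B^{-1+n/p}_{p,\infty}$ for every $p<\infty$ [KT]. We write $a\in VMO^{-1}(\Omega)$ if $\Psi$ can be taken in the $BMO$-closure of the Lipschitz functions in $BMO$. This subspace contains $L^n(\Omega)$.

For $a=\operatorname{div}\Psi$, a tensor $F$ and a tangential boundary field $g_0$, set
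$$S(t)a(x)=-\int_\Omega\Psi(y):\nabla G(t,x,y)\,dy,$$
$$\mathcal LF(x,t)=-\int_0^t\!\!\int_\Omega F(y,s):\nabla G(t-s,x,y)\,dy\,ds,$$
$$\mathcal Pg_0(x,t)=-\int_0^t\!\!\int_{\partial\Omega}g_0(y,s)\cdot\partial_\nu G(t-s,x,y)\,dS(y)\,ds .$$
We shall see that these integrals converge absolutely.

We consider boundary data
$$g=g_0+W|_{\partial\Omega},$$
where $g_0\cdot\nu=0$ and each $W(t)$ is the gradient of a harmonic function in $\Omega$. Thus $W$ is the potential flow carrying the normal component of $g$. A **mild solution** is a solution of
$$u=S(\cdot)a+\mathcal Pg_0+W-\mathcal L(u\otimes u). \tag{1.1}$$

### 1.3. Results

**Theorem 1.** *Let $\Omega$ be admissible. There are $\varepsilon_0,C>0$ such that (i)–(iii) hold whenever*
$$\mathcal N:=\|a\|_{BMO^{-1}(\Omega)}+\operatorname*{ess\,sup}_{t>0}\sqrt t\,\|g_0(t)\|_{L^\infty(\partial\Omega)}+\|W\|_X\le\varepsilon_0 .$$

*(i) There is a unique global mild solution with $\|u\|_X\le C\varepsilon_0$. It satisfies $\|u\|_X\le C\mathcal N$ and is a Lipschitz function of $(a,g_0,W)$.*

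*(ii) It is a weak solution of (NS), with the initial and boundary conditions expressed by (6.1) below.*

*(iii) If $g_0=0$ and $W=0$, then $|u(x,t)|\lesssim\mathcal N\,t^{-1/2}\kappa(x,\sqrt t)$, so the no-slip condition holds pointwise. If also $a\in H$, then $u$ is bounded and weakly continuous in $H$, with $u(0)=a$.*

*Moreover, for zero boundary data and $a\in VMO^{-1}(\Omega)$ of any size, there is a mild solution on some interval $(0,T)$ with $u1_{t<T}\in X$.*

No compatibility condition between $a$ and $g$ is needed. Some extra condition on $g\cdot\nu$ is natural, since bounded normal data can produce unbounded Stokes flows [CC]. Section 6 also shows that the data of [CJ1] can be superposed on those of Theorem 1.

The theorem rests on the following linear estimates.

**Theorem 2.** *Let $\Omega$ be admissible. There is $\beta\in(0,\frac12)$ such that the following hold.*

*(a) For all $x\in\Omega$ and $t>0$,*
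$$\int_\Omega\Big(1+\frac{|x-y|}{\sqrt t}\Big)^\beta|\nabla G(t,x,y)|\,dy\lesssim t^{-1/2}\kappa(x,\sqrt t).$$
*In particular, $\|S(t)\mathbb P\operatorname{div}F\|_\infty\lesssim t^{-1/2}\|F\|_\infty$.*

*(b) $S(t)a$ does not depend on the choice of $\Psi$, and equals $S(t)\mathbb Pa$ if $a\in L^2$. It satisfies $\|S(\cdot)a\|_X\lesssim\|a\|_{BMO^{-1}(\Omega)}$.*

*(c) $\|\mathcal LF\|_X\lesssim\|F\|_Y$.*

*(d) $\|\mathcal Pg_0\|_\infty\lesssim\|g_0\|_\infty$, and $\|\mathcal Pg_0\|_X\lesssim\operatorname{ess\,sup}_t\sqrt t\,\|g_0(t)\|_\infty$.*

The first estimate in (d) is a maximum modulus theorem for tangential data in Lipschitz cylinders. As in [KT], uniqueness in Theorem 1 is asserted among small mild solutions. Planar exterior domains, and Lipschitz domains with $n\ge4$, are not treated.

**Method.** The proof in $\mathbb R^n$ commutes $\mathbb P$ with the heat semigroup and uses the Oseen kernel. Neither tool is available here. We instead construct a right inverse of the divergence that equals a gradient outside a thin boundary layer and has an integrable gradient (Lemma 5). It removes the pressure from the local energy inequality at a cost that can be absorbed.

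Three ideas are borrowed. Localizing at a large multiple of the resolvent scale comes from the Masuda–Stewart method as used in [AGH, GS]. The translation arguments of Section 2 follow Savaré [Sa]. The splitting in Lemma 8 is modelled on [KT, AuF].

## 2. Stationary estimates

Until Section 7 we assume that $\Omega$ is not an exterior domain. We write $\|\cdot\|$ for the $L^2$ norm and $\|\cdot\|_E$ for the $L^2(E)$ norm. For all $x,\rho,\delta$,
$$|B(x,\rho)\cap\{d<\delta\}|\lesssim\delta\rho^{n-1}. \tag{2.1}$$

For $x\in\overline\Omega$ and $r\le4r_0$ there is a *cell* $D=D(x,r)$ with
$$\Omega\cap B(x,r)\subset D\subset\Omega\cap B(x,Cr).$$
If $d(x)\ge r$, take $D=B(x,r)$. Otherwise take a nearest boundary point $z$, write the boundary locally as $y_n=\zeta(y')$, and put
$$D=\{|y'-z'|<2r,\ \zeta(y')<y_n<z_n+10(1+L)r\}.$$

Each cell is star-shaped with respect to a ball of radius comparable to $r$. Hence Poincaré's inequality holds on $D$ with constant $Cr$. Also, Bogovskii's operator solves $\operatorname{div}b=f$ for mean-zero $f$, and maps $L^2(D)\to H^1_0(D)$ and $H_0^1(D)\to H_0^2(D)$ with uniform scale-invariant bounds [Ga, Ch. III].

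We have $V=\{v\in H_0^1(\Omega):\operatorname{div}v=0\}$. This is standard for bounded and exterior Lipschitz domains [Ga, Ch. III]. For graph domains it follows by cutting off and correcting the divergence on a large cell.

We say that $\phi$ is a *Neumann solution* of $\Delta\phi=f$ in a ball $B$ if $\int_\Omega\nabla\phi\cdot\nabla\theta=-\int_\Omega f\theta$ for all $\theta\in H^1(\Omega)$ vanishing outside a compact subset of $B$.

**Lemma 3.** *There is $\gamma\in(0,1)$ such that every Neumann solution of $\Delta\phi=0$ in $B(x,\rho)$, $x\in\overline\Omega$, satisfies*
$$\int_{\Omega\cap B(x,r)}|\nabla\phi|^2\lesssim(r/\rho)^{n-2+2\gamma}\int_{\Omega\cap B(x,\rho)}|\nabla\phi|^2,\qquad r\le\rho. \tag{2.2}$$
*If $z\in\partial\Omega$, $r\le r_0$, and $\phi$ is a Neumann solution of $\Delta\phi=f$ in $B(z,4r)$, then for all $\delta>0$*
$$\int_{\Omega\cap B(z,r)\cap\{d<\delta\}}|\nabla\phi|^2\lesssim\frac\delta r\int_{\Omega\cap B(z,4r)}\big(|\nabla\phi|^2+r^2|f|^2\big). \tag{2.3}$$

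*Proof.* For $\rho\le r_0$, (2.2) is the De Giorgi–Nash estimate, after flattening the boundary and reflecting evenly. In a bounded domain it extends to $\rho\le\operatorname{diam}\Omega$ by changing the constant, and for larger $\rho$ the function $\phi$ is constant.

For (2.3), let $E$ be the integral on the right and put $h=(1+L)\delta$. We may assume $h\le r$. Choose a cutoff $0\le\chi\in C_c^\infty(B(z,2r))$ equal to $1$ on $B(z,r)$. Put $\phi_h=\phi(\cdot+he_n)$ and $\xi=\phi_h-\phi$. Then $\|\xi\|_{\Omega\cap B(z,2r)}\le hE^{1/2}$. By convexity and the equation tested with $\chi\xi$,
$$\int_\Omega\chi(|\nabla\phi_h|^2-|\nabla\phi|^2)\ge2\int_\Omega\chi\nabla\phi\cdot\nabla\xi=-2\int_\Omega\xi\,(\chi f+\nabla\chi\cdot\nabla\phi)\ge-C\frac hrE .$$
By a change of variables, the left side is at most
$$-\int_{\{\zeta<y_n<\zeta+h\}}\chi|\nabla\phi|^2+C\frac hrE.$$
This layer contains $\Omega\cap B(z,r)\cap\{d<\delta\}$, which proves (2.3). ∎

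We use two known results on the stationary system $-\Delta v+\nabla\pi=f$, $\operatorname{div}v=0$.

**(R1)** In the interior, and near a smooth boundary on which $v=0$, the local $H^{k+2}$ norm of $v$ is bounded by the $H^k$ norm of $f$ and the $H^1$ norm of $v$ on a larger ball [Ga, Ch. IV].

**(R2)** Let $n\in\{2,3\}$ and let $D$ be a boundary cell of unit size. There is $q>n$ such that the solution $v\in H_0^1(D)$ with $f\in L^2(D)$ satisfies
$$\|v\|_{W^{1,q}(D)}+\|\nabla v\|_{L^2(\partial D)}\lesssim\|f\|_D .$$
The exponent $q$ and the constant depend only on $L$. Here $v$ is the sum of an $H^2$ field and a homogeneous solution whose gradient has nontangential limits in $L^2(\partial D)$, and this defines $\nabla v$ on $\partial D$. See [FKV, BS, MW], and also [Sh2, Lemma 2.2].

**Lemma 4.** *There are $\alpha\in(0,\frac12)$ and $m\in\mathbb N$ with the following properties. For $v\in D(A)$, $h\in\mathbb R^n$ and $r>0$,*
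$$\|\nabla v(\cdot-h)-\nabla v\|^2_{\mathbb R^n}\lesssim|h|\,\big(r^{-1}\|\nabla v\|^2+r\|Av\|^2\big). \tag{2.4}$$
*For $v\in D(A^{m+1})$, $x\in\Omega$ and $r>0$,*
$$|v(x)|\lesssim\kappa(x,r)\,r^{-n/2}\sum_{j=0}^mr^{2j}\big(\|A^jv\|_{B(x,Cr)}+r\|\nabla A^jv\|_{B(x,Cr)}\big). \tag{2.5}$$
*For $v\in D(A)$, $z\in\partial\Omega$ and $r\le r_0$,*
$$\|\partial_\nu v\|_{L^2(\partial\Omega\cap B(z,r))}\lesssim r^{-1/2}\|\nabla v\|_{B(z,Cr)}+r^{1/2}\|Av\|_{B(z,Cr)}. \tag{2.6}$$

*Proof.* First let $r\le r_0$, and write $-\Delta v+\nabla\pi=f:=Av$. Fix $z\in\partial\Omega$, put $D=D(z,2r)$, and take $\chi$ as in the previous proof. Normalize $\pi$ to have mean zero on $D$. Bogovskii's operator gives $\|\pi\|_D\lesssim\|\nabla v\|_D+r\|f\|_D$.

*Proof of (2.4).* Suppose that $h_n\ge(1+L)|h'|$ and $|h|\le r$, and put $\xi=v(\cdot-h)-v$. Then $\chi\xi\in H_0^1(D)$, so
$$\begin{aligned}\int\chi|\nabla\xi|^2&=\int(\chi(\cdot+h)-\chi)|\nabla v|^2-2\int\chi\nabla v:\nabla\xi,\\ \int\chi\nabla v:\nabla\xi&=\int\big(\chi f\cdot\xi+\pi\nabla\chi\cdot\xi-\nabla v:(\xi\otimes\nabla\chi)\big).\end{aligned}$$
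Since $\|\xi\|_{B(z,2r)}\le|h|\,\|\nabla v\|_{B(z,3r)}$, we obtain
$$\|\nabla\xi\|^2_{B(z,r)}\lesssim|h|\big(r^{-1}\|\nabla v\|^2_{B(z,Cr)}+r\|f\|^2_{B(z,Cr)}\big).$$
Every $h$ is the difference of two vectors of length $\lesssim|h|$ in the above cone. So the estimate holds on $B(z,r/2)$ for all $|h|\le cr$. On interior balls the same calculation works for every direction. Summing over a cover gives (2.4) for $|h|\le cr$, and for larger $|h|$ it is trivial.

*Proof of (2.5) and (2.6).* Each $A^jv$ vanishes on $\partial\Omega$ and solves the stationary system with force $A^{j+1}v$. In the interior and near a smooth boundary, iterating (R1) gives a local $C^1$ bound, and hence (2.5). Near a smooth boundary, (R1) with $k=0$ and the trace theorem give (2.6). Here we use $\|v\|_{B(z,Cr)}\lesssim r\|\nabla v\|_{B(z,Cr)}$.

Near a Lipschitz boundary, let $b\in H_0^2(D)$ be the Bogovskii solution of $\operatorname{div}b=\nabla\chi\cdot v$. Then $\chi v-b$ solves the Dirichlet problem in $D$ with force
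$$\chi f-2\nabla v\,\nabla\chi-v\Delta\chi+\pi\nabla\chi+\Delta b,$$
whose norm is $\lesssim\|f\|_D+r^{-1}\|\nabla v\|_D$. Apply (R2). The field $b$ is $C^{1/2}$, and both $b$ and $\nabla b$ have zero trace. This gives (2.6), and Morrey's inequality gives (2.5) for any $\alpha<\min(\frac12,1-\frac nq)$.

Finally, if $r>r_0$, then $\Omega$ is bounded and $A$ has a spectral gap. In this case (2.4) and (2.5) follow from the case $r=r_0$, provided we take $m\ge n$. ∎

## 3. A weighted resolvent estimate

Fix $\beta=\gamma/2$. Let $Q$ range over the standard grid of cubes of side $\ell$. Put $\omega_Q=(1+\operatorname{dist}(x,Q)/\ell)^\beta$ and
$$\|f\|_{x,\ell}=\sup_Q\omega_Q^{-1}\ell^{-n/2}\|f\|_Q,\qquad\|f\|^*_{x,\ell}=\sum_Q\omega_Q\,\ell^{n/2}\|f\|_Q .$$
These norms are in duality. Covering the cubes of one grid by those of another gives, for $\ell'\le\ell$,
$$(\ell'/\ell)^{n/2}\|f\|_{x,\ell}\lesssim\|f\|_{x,\ell'}\lesssim(\ell/\ell')^{n/2}\|f\|_{x,\ell}. \tag{3.1}$$

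The next lemma is the central step. What matters is that the factor $\varepsilon^{-1/2}$ is $o(\varepsilon^{-1})$.

**Lemma 5.** *Suppose that $r_0\ge1$, $x_0\in\overline\Omega$ and $0<\varepsilon\le1$. Let $f\in L^2(\Omega)$ have mean zero and be supported in $B(x_0,1)$. Then there are $w\in H_0^1(\Omega)$ and a gradient $\nabla\phi\in L^2(\Omega)$ such that $\operatorname{div}w=f$ and*
$$\|\nabla w\|^*_{x_0,1}+\varepsilon^{-1}\|w-\nabla\phi\|^*_{x_0,1}\lesssim\varepsilon^{-1/2}\|f\| .$$

*Proof.* We may assume that $f$ is real and $\|f\|=1$. By Poincaré's inequality on $D=D(x_0,1)$, we have $|\int f\theta|\lesssim\|\nabla\theta\|_D$. So there is $\phi$ with $\|\nabla\phi\|\lesssim1$ and
$$\int_\Omega\nabla\phi\cdot\nabla\theta=-\int_\Omega f\theta\qquad\text{whenever }\nabla\theta\in L^2(\Omega).$$

*Step 1: decay of $\nabla\phi$.* Let $\rho\ge1$, and let $\Xi\in L^2(\Omega)$ vanish on $B(x_0,\rho)$. Let $\nabla\psi$ be its orthogonal projection onto the gradients. Then $\psi$ is a Neumann solution of $\Delta\psi=0$ in $B(x_0,\rho)$, and (2.2) gives
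$$\Big|\int\nabla\phi\cdot\Xi\Big|=\Big|\int f\psi\Big|\lesssim\|\nabla\psi\|_D\lesssim\rho^{1-n/2-\gamma}\|\Xi\| .$$
Hence $\|\nabla\phi\|^2_{\Omega\setminus B(x_0,\rho)}\lesssim\rho^{2-n-2\gamma}$.

Write $\langle y\rangle=1+|y-x_0|$ and $\Omega_\rho=\Omega\cap\{\rho\le\langle y\rangle<2\rho\}$ for $\rho=1,2,4,\dots$. We claim that
$$\int_{\Omega_\rho\cap\{d<\delta\}}|\nabla\phi|^2\lesssim\min(1,\delta/\rho)\,\rho^{2-n-2\gamma}. \tag{3.2}$$
Choose $c\le1/20$ such that $c\rho\le r_0$ whenever $\Omega_\rho\ne\emptyset$. If $\delta\ge c\rho/2$, the claim follows from the decay just proved. Otherwise cover $\Omega_\rho\cap\{d<\delta\}$ by boundedly many boundary balls of radius $c\rho$ and apply (2.3). For $\rho\ge4$, the enlarged balls miss $B(x_0,\rho/2)$ and hence the support of $f$. For $\rho<4$, use $\|\nabla\phi\|+\|f\|\lesssim1$. This proves (3.2).

*Step 2: construction of $w$.* Choose $0\le\eta\le1$ with $\eta=0$ on $\{d\le\varepsilon\}$, $\eta=1$ on $\{d\ge2\varepsilon\}$ and $|\nabla\eta|\lesssim1/\varepsilon$. Let $\{z_j\}$ be a maximal $\varepsilon$-separated subset of $\partial\Omega$. Choose cutoffs $\chi_j\in C_c^\infty(B(z_j,4\varepsilon))$ with $|\nabla\chi_j|\lesssim1/\varepsilon$ and $\sum\chi_j=1$ on $\{d\le2\varepsilon\}$. Put
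$$f_j=\chi_j(1-\eta)f+\nabla\big(\chi_j(1-\eta)\big)\cdot\nabla\phi .$$
The equation for $\phi$, tested with $\chi_j(1-\eta)$, shows that $f_j$ has mean zero. Let $b_j\in H_0^1(D(z_j,4\varepsilon))$ solve $\operatorname{div}b_j=f_j$, with
$$\varepsilon^{-1}\|b_j\|+\|\nabla b_j\|\lesssim\|f\|_{B(z_j,4\varepsilon)}+\varepsilon^{-1}\|\nabla\phi\|_{\Omega\cap B(z_j,4\varepsilon)}. \tag{3.3}$$
Set $w=\eta\nabla\phi+\sum_jb_j$. By interior regularity and bounded overlap of the cells, $w\in H_0^1(\Omega)$. Since $\sum f_j=(1-\eta)f-\nabla\eta\cdot\nabla\phi$, we have $\operatorname{div}w=f$.

*Step 3: summation.* Put $N=|\nabla w|+\varepsilon^{-1}|w-\nabla\phi|$ and
$$\sigma(y)=\varepsilon+\min(d(y),\langle y\rangle).$$
The function $\sigma$ is $1$-Lipschitz, and $\sigma\approx\varepsilon$ on the supports of $1-\eta$ and of the $b_j$. If $d(y)\ge\varepsilon$, then, with $\sigma=\sigma(y)$,
$$\|\nabla^2\phi\|_{B(y,\sigma/8)}\lesssim\sigma^{-1}\|\nabla\phi\|_{B(y,\sigma/4)}+\|f\|_{B(y,\sigma/4)} .$$
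On these balls, and on the cells in (3.3), both $\sigma$ and $\langle\cdot\rangle$ vary by bounded factors. A cover with bounded overlap therefore gives
$$\int_{\Omega_\rho}(1+\sigma)N^2\lesssim\sum_{\rho'\approx\rho}\int_{\Omega_{\rho'}}(1+\sigma)\big(\sigma^{-2}|\nabla\phi|^2+|f|^2\big).$$
The term with $f$ is bounded and occurs only for $\rho\lesssim1$. For the other term, split into the sets where $\sigma\approx\delta$, with $\delta$ dyadic and $\varepsilon\lesssim\delta\lesssim\rho$. By (3.2),
$$\int_{\Omega_\rho}(1+\sigma)N^2\lesssim\rho^{2-n-2\gamma}\sum_\delta\frac\delta\rho\Big(\frac1{\delta^2}+\frac1\delta\Big)\lesssim\varepsilon^{-1}\rho^{1-n-2\gamma}\log(2\rho).$$

On each unit cube $Q$, the function $1+\sigma$ is comparable to a constant $m_Q$. By (2.1),
$$\sum_{Q\cap\Omega_\rho\neq\emptyset}m_Q^{-1}\lesssim\int_{B(x_0,C\rho)}\Big(\frac1{1+d(y)}+\frac1{\langle y\rangle}\Big)dy\lesssim\rho^{n-1}\log(2\rho).$$
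The Cauchy–Schwarz inequality now gives
$$\sum_{Q\cap\Omega_\rho\ne\emptyset}\|N\|_Q\lesssim\varepsilon^{-1/2}\rho^{-\gamma}\log(2\rho).$$
Multiply by $\rho^\beta$ and sum over dyadic $\rho$. The sum converges because $\beta<\gamma$. ∎

For $F\in L^2(\Omega)$ and $\lambda\ne0$ with $|\arg\lambda|\le3\pi/4$, let $u_\lambda$ be the element of the complexified space $V$ such that
$$\lambda\int u_\lambda\cdot v+\int(\nabla u_\lambda+F):\nabla v=0\qquad\text{for all }v\in V. \tag{3.4}$$

**Proposition 6.** *For $\ell=|\lambda|^{-1/2}$ and every $x\in\overline\Omega$,*
$$\ell^{-1}\|u_\lambda\|_{x,\ell}+\|\nabla u_\lambda\|_{x,\ell}\lesssim\|F\|_{x,\ell}.$$

*Proof.* Let $\varepsilon$ be a small constant, to be chosen. If $\ell>\varepsilon r_0$, then $\Omega$ is bounded, and $\|\cdot\|_{x,\ell}\approx\ell^{-n/2}\|\cdot\|$ for functions on $\Omega$. The claim is then the energy estimate.

Otherwise, dilate so that $\ell=\varepsilon$; then $r_0\ge1$. Write $u=u_\lambda$ and
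$$M=\varepsilon^{-1}\|u\|_{x,1}+\|\nabla u\|_{x,1}<\infty,\qquad N=\|F\|_{x,1}.$$
Fix $x_0\in\overline\Omega$ and put $\Lambda=(1+|x-x_0|)^\beta$, so that $\|\cdot\|_{x_0,1}\le\Lambda\|\cdot\|_{x,1}$.

Choose a cutoff $0\le\chi\in C_c^\infty(B(x_0,1))$ equal to $1$ on $B(x_0,\frac12)$. Apply Lemma 5 to
$$f=\operatorname{div}(\chi\bar u)=\nabla\chi\cdot\bar u,\qquad\|f\|\lesssim\varepsilon\Lambda M .$$
Then $\chi\bar u-w\in V$. Test (3.4) with this field and use $\int u\cdot\nabla\phi=0$:
$$\begin{aligned}\lambda\int\chi|u|^2+\int\chi|\nabla u|^2={}&-\int\chi F:\nabla\bar u-\int(\nabla u+F):(\bar u\otimes\nabla\chi)\\&+\lambda\int u\cdot(w-\nabla\phi)+\int(\nabla u+F):\nabla w .\end{aligned}$$
The first two terms on the right are $\lesssim\Lambda^2\big(NM+\varepsilon(M+N)M\big)$. Since $|\lambda|=\varepsilon^{-2}$, the last two are bounded by
$$\Lambda(M+N)\big(\varepsilon^{-1}\|w-\nabla\phi\|^*_{x_0,1}+\|\nabla w\|^*_{x_0,1}\big)\lesssim\varepsilon^{1/2}\Lambda^2(M+N)M .$$
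The modulus of the left side is $\gtrsim\int\chi(\varepsilon^{-2}|u|^2+|\nabla u|^2)$. Dividing by $\Lambda^2$ and taking the supremum over $x_0$ gives
$$M^2\le C\big(NM+\varepsilon^{1/2}M^2\big),$$
with $C$ independent of $\varepsilon$. Fix $\varepsilon$ so that $C\varepsilon^{1/2}\le\frac12$. Then $M\lesssim N$, and (3.1) finishes the proof. ∎

## 4. The Green tensor

The operator $A$ is injective and $\|A^{1/2}v\|=\|\nabla v\|$. Hence $(\mathcal RF,A^{1/2}v)=-\int F:\nabla v$ defines a contraction $\mathcal R:L^2\to H$. We have
$$K(t)=A^{1/2}S(t)\mathcal R,\qquad u_\lambda=A^{1/2}(\lambda+A)^{-1}\mathcal RF .$$

**Proposition 7.** *For $j\ge0$, $x\in\Omega$ and $t>0$,*
$$\|\nabla A^jG(t,x,\cdot)\|^*_{x,\sqrt t}\lesssim_j t^{-j-1/2}\kappa(x,\sqrt t). \tag{4.1}$$
*There is $\vartheta>0$ such that, for $|h|\le\sqrt t$,*
$$\int_{\mathbb R^n}\Big(1+\frac{|x-y|}{\sqrt t}\Big)^{\beta/2}|\nabla G(t,x,y-h)-\nabla G(t,x,y)|\,dy\lesssim\Big(\frac{|h|}{\sqrt t}\Big)^\vartheta\frac{\kappa(x,\sqrt t)}{\sqrt t}. \tag{4.2}$$

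*Proof.* By dilation we may take $t=1$. Write $\kappa=\kappa(x,1)$. Let $\Gamma$ be the boundary of $\{|\lambda|>1,\ |\arg\lambda|<3\pi/4\}$. Then
$$A^jK(1)F=\frac1{2\pi i}\int_\Gamma(-\lambda)^je^\lambda u_\lambda\,d\lambda\qquad\text{in }V.$$
Apply Proposition 6. Changing scale by (3.1) costs a power of $|\lambda|$, which $e^\lambda$ absorbs. Thus
$$\|A^jK(1)F\|_{x,1}+\|\nabla A^jK(1)F\|_{x,1}\lesssim_j\|F\|_{x,1}.$$
By (2.5), it follows that $|A^jK(1)F(x)|\lesssim_j\kappa\|F\|_{x,1}$.

Estimate (2.5) also shows that $v\mapsto S(t)v(x)$ is bounded on $H$, so $G$ is well defined. It satisfies $G(t,x,\cdot)=S(t-s)G(s,x,\cdot)$. Hence it lies in every $D(A^k)$, and $\partial_tG=-AG$. It is weakly continuous in $x$, so we may choose jointly measurable representatives. Moreover,
$$A^jK(1)F(x)=\big(K(\tfrac12)F,A^jG(\tfrac12,x,\cdot)\big)=-\int F:\nabla A^jG(1,x,\cdot).$$
Now (4.1) follows by duality. The case $j=0$ and the Cauchy–Schwarz inequality on each cube give **Theorem 2(a)**.

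By (4.1), $\|\nabla G\|+\|\nabla AG\|\lesssim\kappa$, and therefore $\|AG\|\lesssim\kappa$. So (2.4) gives $\|\nabla G(\cdot-h)-\nabla G\|\lesssim\kappa|h|^{1/2}$. Use this on $B(x,R)$, $R\ge1$, and Theorem 2(a) outside that ball. The left side of (4.2) is then
$$\lesssim\kappa\big(R^{(n+\beta)/2}|h|^{1/2}+R^{-\beta/2}\big).$$
Taking $R=|h|^{-1/(n+2\beta)}$ proves (4.2). ∎

## 5. Proof of Theorem 2(b)–(d)

### 5.1. Initial data

Let $\|\Psi\|_{BMO}\le1$, and write $\Psi_B$ for the mean of $\Psi$ over $B$. If $Q$ has side $\sqrt t$, the John–Nirenberg inequality bounds the $L^2$ mean of $\Psi-\Psi_{B(x,\sqrt t)}$ over $Q$ by $C\log(2+\operatorname{dist}(x,Q)/\sqrt t)$. Hence $\|\Psi-\Psi_{B(x,\sqrt t)}\|_{x,\sqrt t}\lesssim1$. By (4.1), the integral defining $S(t)a$ converges absolutely.

*Consistency.* Suppose that $\operatorname{div}\Psi=a\in L^2(\Omega)$ in $\Omega$. Take $t=1$, and let $\chi_R$ be a cutoff between $B(x,R)$ and $B(x,2R)$. Since $\chi_RG\in H_0^1(\Omega)$ has bounded support,
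$$-\int\Psi:\nabla(\chi_RG)=\int a\cdot\chi_RG .$$
For a unit cube $Q$ meeting $\operatorname{supp}\nabla\chi_R$, choose $e=\pm e_1$ pointing away from $x$. Since $G\in H^1(\mathbb R^n)$,
$$\|G\|_Q\le2\sum_{k\ge0}\|\nabla G\|_{Q+ke}.$$
The cubes on the right are at distance $\gtrsim R$ from $x$, and each occurs for $O(R)$ choices of $Q$. By (4.1), $\sum_Q\|G\|_Q\lesssim R^{1-\beta}$. So the term containing $\nabla\chi_R$ is $O(R^{-\beta}\log R)$.

Letting $R\to\infty$ gives $S(t)a=S(t)\mathbb Pa$. The case $a=0$ shows that $S(t)a$ is independent of $\Psi$. In particular, we may subtract constants from $\Psi$, and (4.1) gives
$$|S(t)a(x)|\lesssim t^{-1/2}\kappa(x,\sqrt t). \tag{5.1}$$

*The Carleson estimate.* Fix $B=B(x_0,r)$. Write $\Psi-\Psi_B=\Psi_1+\Psi_2$, where $\Psi_1$ is the restriction to $2B$. By the spectral theorem,
$$\int_0^\infty\|K(t)\Psi_1\|^2dt=\tfrac12\|\mathcal R\Psi_1\|^2\lesssim r^n.$$
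Let $x\in B\cap\Omega$ and $t<r^2$. If a cube $Q$ of side $\sqrt t$ meets the support of $\Psi_2$, then $\rho:=\sqrt t+\operatorname{dist}(x,Q)\gtrsim r$, and the $L^2$ mean of $\Psi_2$ over $Q$ is $\lesssim\log(2+\rho/\sqrt t)$. Hence $\|\Psi_2\|_{x,\sqrt t}\lesssim(\sqrt t/r)^{\beta/2}$, and
$$\int|\Psi_2||\nabla G(t,x,\cdot)|\lesssim t^{-1/2}(\sqrt t/r)^{\beta/2}. \tag{5.2}$$
The square of this bound has integral $\lesssim r^n$ over $B\times(0,r^2)$. This proves **(b)**.

### 5.2. The Duhamel operator

Let $J_sf(y)$ be the mean of $f$ over $B(y,\sqrt s)$. Let $\|F\|_1$ be the space-time $L^1$ norm.

**Lemma 8.** *For $F\in Y\cap L^1$,*
$$\Big\|\int_0^\infty J_s|F(s)|\,ds\Big\|^2\lesssim\|F\|_Y\|F\|_1. \tag{5.3}$$
*If $F$ is also supported in a compact subset of $\mathbb R^n\times(0,\infty)$, then*
$$\int_0^\infty\|\mathcal LF(t)\|^2dt\lesssim\|F\|_Y\|F\|_1. \tag{5.4}$$

*Proof.* The left side of (5.3) equals
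$$2\iint_{s'<s}\big(|F(s)|,J_sJ_{s'}|F(s')|\big)\,ds'\,ds.$$
For $s'<s$, the kernel of $J_sJ_{s'}$ is at most $Cs^{-n/2}1_{|y-y'|<2\sqrt s}$. Thus $\int_0^sJ_sJ_{s'}|F(s')|\,ds'\lesssim\|F\|_Y$ pointwise, which proves (5.3).

For (5.4), note that
$$\int_0^\infty s\|F(s)\|^2ds\le\|F\|_Y\|F\|_1. \tag{5.5}$$
Put $Z=\int_0^\infty S(s)\mathcal RF(s)\,ds$. Then
$$\mathcal LF(t)=A^{1/2}S(t)Z+\int_0^\infty k(t,s,A)\mathcal RF(s)\,ds,$$
where
$$k(t,s,\mu)=\mu^{1/2}\big(e^{-(t-s)\mu}1_{s<t}-e^{-(t+s)\mu}\big).$$
This kernel maps $L^2(s\,ds)$ to $L^2(dt)$, uniformly in $\mu>0$. To see this, scale to $\mu=1$. For $s<t$ the kernel is at most $\sqrt{2s}\,e^{-(t-s)}$, and Young's inequality applies. The part $s>t$ is Hilbert–Schmidt, since $\iint_{t<s}e^{-2(t+s)}s^{-1}\,dt\,ds<\infty$.

By the spectral theorem and (5.5), the second term in $\mathcal LF$ satisfies the required bound. The first term has squared space-time norm $\frac12\|Z\|^2$. It remains to estimate $Z$.

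For $v\in V$, put $E_sv=\nabla S(s)v-J_s\nabla v$. Then
$$-(Z,A^{1/2}v)=\Big(\int_0^\infty J_sF(s)\,ds,\nabla v\Big)+\int_0^\infty(F(s),E_sv)\,ds.$$
In view of (5.3) and (5.5), it suffices to prove
$$\int_0^\infty\|E_sv\|^2\frac{ds}s\lesssim\|\nabla v\|^2. \tag{5.6}$$

Let $v_j$ be the spectral component of $v$ corresponding to $[4^j,4^{j+1})$, $j\in\mathbb Z$. The spectral theorem and (2.4) with $r=2^{-j}$ give
$$\|\nabla(S(s)v_j-v_j)\|\lesssim4^js\|\nabla v_j\|,\qquad\|\nabla v_j-J_s\nabla v_j\|\lesssim(2^j\sqrt s)^{1/2}\|\nabla v_j\|.$$
Also $\|\nabla S(s)v_j\|+\|\nabla J_sv_j\|\lesssim s^{-1/2}\|v_j\|$. Together,
$$\|E_sv_j\|\lesssim\min\big(2^j\sqrt s,(2^j\sqrt s)^{-1}\big)^{1/2}\|\nabla v_j\| .$$
Since $\sum_j\|\nabla v_j\|^2=\|\nabla v\|^2$, Schur's test gives (5.6). ∎

**Lemma 9.** *Suppose that $F\in Y$ vanishes on $B(x,R)\times(0,t)$, where $R\ge0$. Then*
$$\int_0^t\!\!\int|\nabla G(t-s,x,y)||F(y,s)|\,dy\,ds\lesssim\frac{\kappa(x,\sqrt t)}{\sqrt t}\Big(1+\frac R{\sqrt t}\Big)^{-\beta/2}\|F\|_Y .$$

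*Proof.* Take $t=1$ and $\|F\|_Y=1$, and write $\kappa=\kappa(x,1)$. For $\tau\le1$ we have $\kappa(x,\sqrt\tau)\le\tau^{-\alpha/2}\kappa$. By Theorem 2(a), the times $s\ge\frac12$ contribute at most
$$C\kappa(1+R)^{-\beta}\int_0^{1/2}\tau^{-(1+\alpha)/2}d\tau\lesssim\kappa(1+R)^{-\beta}.$$

For $s<\frac12$, put $k_s=|\nabla G(1-s,x,\cdot)|$ and write
$$\int k_s|F(s)|=\int(k_s-J_sk_s)|F(s)|+\int k_s\,J_s|F(s)| .$$
By (4.2) and $|F(s)|\le1/s$, the first term is $\lesssim\kappa(1+R)^{-\beta/2}s^{\vartheta/2-1}$. This is integrable in $s$.

For the second term, note that
$$k_s\le k^*:=|\nabla G(1,x,\cdot)|+\int_{1/2}^1|\nabla AG(\tau,x,\cdot)|\,d\tau,$$
and $\|k^*\|^*_{x,1}\lesssim\kappa$ by (4.1). Put $\Phi=\int_0^{1/2}J_s|F(s)|\,ds$. For a unit cube $Q$, apply (5.3) to $F1_{3Q\times(0,1)}$ to get $\|\Phi\|_Q\lesssim1$. Since $\Phi(y)=0$ for $|y-x|<R-1$, we have $\|\Phi\|_{x,1}\lesssim(1+R)^{-\beta}$. Therefore $\int k^*\Phi\lesssim\kappa(1+R)^{-\beta}$. ∎

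Taking $R=0$ shows that $\mathcal LF$ converges absolutely and
$$|\mathcal LF(x,t)|\lesssim t^{-1/2}\kappa(x,\sqrt t)\|F\|_Y. \tag{5.7}$$
By truncation, dominated convergence and Fatou's lemma, (5.4) now holds for every $F\in Y\cap L^1$.

Given $B=B(x_0,r)$, write $F=F_1+F_2$ with $F_1=F1_{2B\times(0,r^2)}$. By (5.4), $\iint|\mathcal LF_1|^2\lesssim r^n\|F\|_Y^2$. By Lemma 9,
$$|\mathcal LF_2|\lesssim t^{-1/2}(\sqrt t/r)^{\beta/2}\|F\|_Y\qquad\text{on }B\times(0,r^2).$$
The square of this bound also has integral $\lesssim r^n\|F\|_Y^2$ over that set. This proves **(c)**.

### 5.3. Boundary data

Fix $x$, write $d=d(x)$, and put $p(\tau)=\int_{\partial\Omega}|\partial_\nu G(\tau,x,\cdot)|\,dS$.

Let $\ell=\sqrt\tau\le r_0$, and cover $\partial\Omega$ by boundary balls $B_j$ of radius $\ell$ with bounded overlap. Since $AG$ vanishes outside $\Omega$, we have $\|AG\|_{CB_j}\lesssim\ell\|\nabla AG\|_{CB_j}$. By (2.6) and (4.1),
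$$p(\tau)\lesssim\ell^{n/2-1}\sum_j\big(\|\nabla G\|_{CB_j}+\ell^2\|\nabla AG\|_{CB_j}\big)\lesssim\frac1\tau\min\Big(\Big(\frac d\ell\Big)^\alpha,\Big(\frac\ell d\Big)^\beta\Big).$$

If $\ell>r_0$, then $\partial\Omega$ is compact, and we normalize $r_0=1$. Estimate (2.6) at scale $1$ gives $p(\tau)\lesssim\|\nabla G\|_B+\|\nabla AG\|_B$ for a fixed ball $B\supset\partial\Omega$. For $n\ge3$, (4.1) then yields
$$p(\tau)\lesssim\tau^{-5/4}(1+d/\ell)^{-\beta}.$$
For $n=2$ the domain is bounded, and the same estimate follows from $\|\nabla G\|\lesssim\|\nabla AG\|\lesssim\tau^{-2}$.

In all cases, therefore,
$$\int_0^\infty p(\tau)\,d\tau\lesssim1,\qquad p(\tau)\lesssim\tau^{-1}\min(1,\sqrt\tau/d)^\beta .$$
The first inequality gives $\|\mathcal Pg_0\|_\infty\lesssim\|g_0\|_\infty$. If $|g_0(\cdot,s)|\le s^{-1/2}$, splitting the time integral at $s=t/2$ gives
$$|\mathcal Pg_0(x,t)|\le\int_0^tp(t-s)s^{-1/2}ds\lesssim t^{-1/2}\min(1,\sqrt t/d(x))^\beta. \tag{5.8}$$
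Finally, by (2.1) and $2\beta<1$,
$$\int_0^{r^2}\!\!\int_{B(x_0,r)}t^{\beta-1}d(x)^{-2\beta}\,dx\,dt\lesssim r^n .$$
This proves **(d)**. ∎

## 6. Proof of Theorem 1

**Existence and uniqueness.** Put $U=S(\cdot)a+\mathcal Pg_0+W$. By Theorem 2,
$$\|U\|_X\le C_1\mathcal N,\qquad\|\mathcal L(u\otimes v)\|_X\le C_2\|u\|_X\|v\|_X .$$
If $8C_1C_2\varepsilon_0\le1$, the map $u\mapsto U-\mathcal L(u\otimes u)$ is a contraction of the ball of radius $2C_1\varepsilon_0$ in $X$. This proves (i).

**Weak formulation.** Let $v\in D(A)$ have bounded support, and suppose that $Av=\mathbb Pf$ for some $f\in L^2(\Omega)$ of bounded support. In a bounded domain every $v\in D(A)$ is allowed. In general, every solenoidal $v\in C_c^\infty(\overline\Omega)$ vanishing on $\partial\Omega$ is allowed, with $f=-\Delta v$.

We claim that $w=u-W$ is solenoidal with zero normal trace, and that for every $\theta\in C_c^1([0,\infty))$,
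$$\int_0^\infty\!\!\int_\Omega\big[w\cdot(\theta'v-\theta f)+\theta\,(u\otimes u):\nabla v\big]=\theta(0)\int_\Omega\Psi:\nabla v+\int_0^\infty\!\theta\int_{\partial\Omega}g_0\cdot\partial_\nu v. \tag{6.1}$$
This is the usual formulation by transposition. For solenoidal $v\in C_c^\infty(\Omega)$, the field $W$ drops out, and (6.1) is the distributional form of (NS) with initial value $a$.

Write $w=S(\cdot)a+\mathcal Pg_0-\mathcal LF$ with $F=u\otimes u$. The claim is linear in $(\Psi,g_0,F)$, and we prove it for arbitrary $F\in Y$.

First suppose that $\Psi,g_0,F$ have bounded spatial support and that $F$ vanishes for small times. By (2.6), $\|\partial_\nu S(\tau)\|_{H\to L^2(\partial\Omega)}\lesssim\tau^{-3/4}$ for small $\tau$. Hence $w\in L^1_{\rm loc}([0,\infty);H)$, and
$$(w(t),v)=-(\Psi,\nabla S(t)v)+\int_0^t\Big[(F(s),\nabla S(t-s)v)-\int_{\partial\Omega}g_0(s)\cdot\partial_\nu S(t-s)v\Big]ds .$$
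For $v\in D(A^2)$, differentiation gives (6.1) with $Av$ in place of $f$. Density extends this to $v\in D(A)$. Since $(w,Av)=(w,f)$, the claim holds in this case.

Now remove the time truncation of $F$ by (5.4). Then remove the spatial truncations, using the argument for (5.2) for $\Psi$, Lemma 9 for $F$, and dominated convergence with (5.8) for $g_0$. In each step $w$ converges in $L^2$ on bounded subsets of $\Omega\times(0,\infty)$. Both (6.1) and the identities $\int_\Omega w\cdot\nabla\psi=0$, $\psi\in C_c^\infty(\mathbb R^n)$, pass to the limit. This proves (ii).

**Zero boundary data.** The pointwise bound in (iii) follows from (5.1) and (5.7). If $a\in H$, use
$$\|\mathcal L(u\otimes u)(t)\|\le\int_0^t(t-s)^{-1/2}s^{-1/2}ds\;\|u\|_X\sup_s\|u(s)\| .$$
For small $\varepsilon_0$, the Picard iterates are therefore bounded in $L^\infty(0,\infty;H)$, and so is $u$. By (6.1), $u$ has a weakly continuous representative with $u(0)=a$.

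**Large data.** If $\Psi\in BMO$ is Lipschitz, then $|\Psi(y)-\Psi(x)|\le C_\Psi|x-y|^\beta$. Theorem 2(a) gives $\|S(t)a\|_\infty\lesssim C_\Psi t^{(\beta-1)/2}$. Hence $\|1_{t<T}S(t)a\|_X\to0$ as $T\to0$. By Theorem 2(b) and density, this holds for every $a\in VMO^{-1}(\Omega)$. The contraction argument then applies on $(0,T)$ for small $T$. ∎

**Boundary data that are singular at positive times.** Let $q=n+2$ and $\mathcal Z=L^q(\Omega\times(0,\infty))$.

**Corollary 10.** *The map $(u,v)\mapsto\mathcal L(u\otimes v)$ is bounded on $X+\mathcal Z$. Consequently, if $\mathcal N$ is small and $U_1$ is a Stokes flow that is small in $\mathcal Z$, then $u=U+U_1-\mathcal L(u\otimes u)$ has a unique small solution in $X+\mathcal Z$.*

*Proof.* The norms of $K(t)$ on $L^2$ and on $L^\infty$ are $\lesssim t^{-1/2}$. By (4.1), its norm from $L^2$ to $L^\infty$ is $\lesssim t^{-1/2-n/4}$. Interpolation gives
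$$\|K(t)\|_{L^q\to L^q}\lesssim t^{-1/2},\qquad\|K(t)\|_{L^{q/2}\to L^q}\lesssim t^{-1+1/q}.$$
The second bound and the Hardy–Littlewood–Sobolev inequality in time give boundedness $\mathcal Z\times\mathcal Z\to\mathcal Z$. For one factor in $X$ and one in $\mathcal Z$, the first bound leads to the kernel $(t-s)^{-1/2}s^{-1/2}1_{s<t}$. It is bounded on $L^q(0,\infty)$ by Minkowski's inequality, since
$$\int_0^1(1-s)^{-1/2}s^{-1/2-1/q}ds<\infty.$$
Theorem 2(c) handles $X\times X$. ∎

In the half-space, [CJ1, Theorem 1.2] gives such a flow $U_1$ for all the small critical data of that paper, because its solution space embeds in $L^{n+2}$. Those data can therefore be added to the data of Theorem 1.

## 7. Exterior domains

Let $\Omega\subset\mathbb R^3$ be an exterior Lipschitz domain. Write $B_r=B(0,r)$, and dilate so that $\mathbb R^3\setminus\Omega\subset B_1$. Estimate (2.1) remains true, and Section 2 applies at scales $r\le r_0$.

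It suffices to prove, at all larger scales, the $L^2$ Poincaré and Bogovskii bounds on cells, together with (2.2)–(2.5). Then Lemma 5 holds without the assumption $r_0\ge1$, and the main argument of Proposition 6 applies to every $\lambda$. Sections 4–6 are unchanged, since they use (2.6) only for $r\le r_0$. Scales comparable to $1$ are handled by changing constants, so we consider large scales.

**Cells.** If $B(x,r)$ meets $\partial\Omega$, use the cell $\Omega\cap B_{Cr}$. Poincaré's inequality follows by extending a function across the obstacle, with gradient norm controlled by that on $\Omega\cap B_2$.

Given a mean-zero $f$ on the cell, extend it by zero and solve $\operatorname{div}b=f$ in $H_0^1(B_{Cr})$. Let $\chi\in C_c^\infty(B_2)$ equal $1$ on $B_1$. Then $\operatorname{div}(\chi b)$ has mean zero on $\Omega\cap B_2$. Replace $\chi b$ by a field in $H_0^1(\Omega\cap B_2)$ with the same divergence. The resulting bound is uniform in $r$, because $\|b\|_{B_2}\lesssim\|b\|_{L^6}\lesssim\|\nabla b\|$.

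**Neumann estimates.** Volume doubling and Poincaré's inequality now hold at all scales, and the intrinsic distance in $\Omega$ is comparable to the Euclidean one. The De Giorgi–Nash–Moser theory therefore gives (2.2) at all scales; see [GSC].

Let $\phi$ be a Neumann solution of $\Delta\phi=f$ in $B_r$, and put $I(R)=\|\nabla\phi\|^2_{\Omega\cap B_R}$. Compare $\phi$ with the homogeneous Neumann solution having the same values on $\partial B_R$. This gives
$$I(\delta)\lesssim(\delta/R)^{1+2\gamma}I(R)+R^2\|f\|^2_{B_r},\qquad 2\le\delta\le R\le r.$$
Campanato's iteration yields $I(\delta)\lesssim(\delta/r)\big(I(r)+r^2\|f\|^2_{B_r}\big)$. This proves (2.3) for $\delta\gtrsim1$. For smaller $\delta$, apply (2.3) at scale $r_0$ and then this bound for $I(C)$.

**Stokes estimates.** Let $v\in D(A)$, let $r\ge8$, and put
$$E=r^{-3/2}\|v\|_{B_{2r}}+r^{-1/2}\|\nabla v\|_{B_{2r}}+r^{1/2}\|Av\|_{B_{2r}} .$$
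Cut off $v$ in $B_{2r}\setminus B_r$ and correct the divergence on that annulus, as in Lemma 4. We obtain $\tilde v\in V$, equal to $v$ on $B_r$. It solves the stationary system with a force $f$ supported in $\overline{B_{2r}}$ and satisfying $r^{1/2}\|f\|\lesssim E$.

Let $v^0$ be the Stokes potential of $f$ in $\mathbb R^3$. Its kernel is $O(|x|^{-1})$. This fact and the energy estimates give
$$\|v^0\|_\infty+r^{-1/2}\|\nabla v^0\|+r^{1/2}\|\nabla^2v^0\|\lesssim E.$$
Let $v^1$ be a solenoidal cutoff of $v^0$, equal to $v^0$ on $B_2$ and supported in $\overline{B_3}$, with $\|v^1\|_{H^2}\lesssim E$. Put
$$v^2=\tilde v-(v^0-v^1).$$
This field is solenoidal, vanishes outside $\Omega$, and solves the stationary system in $\Omega$ with force $-\Delta v^1$. The energy estimate gives $\|v^2\|_{L^6}+\|\nabla v^2\|\lesssim E$.

For $n=3$, the local arguments of Lemma 4 at scale $r_0$ require only an $L^2$ force. Applied to $v^2$, they give
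$$|v^2|\lesssim\min(1,d)^\alpha E,\qquad\|\nabla v^2(\cdot-h)-\nabla v^2\|^2\lesssim|h|E^2 .$$
The field $v^0-v^1$ satisfies the same two bounds. The first holds because this field is $O(E)$ and vanishes on $B_2$. The second follows from
$$\|\nabla v^i(\cdot-h)-\nabla v^i\|^2\lesssim|h|\,\|\nabla v^i\|\,\|\nabla^2v^i\|,\qquad i=0,1 .$$

Hence $\tilde v$ satisfies both bounds. This gives (2.5) for $x\in B_r$, and the translation estimate for $v$ on $B_{r/2}$ when $|h|\le r/2$. Elsewhere we use the interior estimates on balls of radius comparable to $r$. Finally, Sobolev's inequality gives $\|v\|_{B_{2r}}\lesssim r\|\nabla v\|$, so
$$E^2\lesssim r^{-1}\|\nabla v\|^2+r\|Av\|^2.$$
This proves (2.4) and (2.5) at all scales, and completes the proofs of Theorems 1 and 2. ∎
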